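\documentclass[11pt]{amsart}

\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Alt--Caffarelli--Friedman estimate in nondivergence form]
{The Alt--Caffarelli--Friedman Estimate,\\ Nondivergence Operators and Spirals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two nonnegative subsolutions of a uniformly elliptic operator in
nondivergence form, with disjoint positivity sets, satisfy
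$u(x)v(y)\leqslant C|x-y|^2$ whenever the modulus of continuity of the
coefficients is square Dini. Bounded drifts and right-hand sides are allowed.
This gives the Caffarelli--Jerison--Kenig bound for nondivergence operators
with H\"older coefficients, and Lipschitz regularity in the associated
two-phase problems with a general flux condition. Spiral examples show that
the square Dini condition cannot be weakened. They also show that the
Friedland--Hayman inequality fails for measurable coefficients arbitrarily
close to the identity. The defect is of exactly second order.
\end{abstract}

\maketitle

\section{Introduction}

Let $B_r$ be the ball of radius $r$ about the origin of $\R^n$,
$n\geqslant2$. We call two continuous functions $u,v:B_1\to[0,1]$ a
\emph{segregated pair} if $uv\equiv0$, and we write $M_u(r)=\sup_{B_r}u$.
Alt, Caffarelli and Friedman \cite{ACF} proved that for a subharmonic
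segregated pair the quantity
\begin{equation}\label{Phi}
\Phi(r)=\frac1{r^4}\int_{B_r}\frac{|\nabla u|^2}{|x|^{n-2}}\,dx
\int_{B_r}\frac{|\nabla v|^2}{|x|^{n-2}}\,dx
\end{equation}
is nondecreasing. Their proof rests on the inequality of Friedland and Hayman
\cite{FH}, by which the degrees of two nontrivial homogeneous subharmonic
phases add up to at least $2$. For Lipschitz regularity in two-phase free
boundary problems one needs only an upper bound for $\Phi$. For harmonic
phases vanishing at the origin, such a bound amounts to
\begin{equation}\label{growth}
M_u(r)\,M_v(r)\leqslant Cr^2 .
\end{equation}

Caffarelli, Jerison and Kenig \cite{CJK} showed that $\Phi$ stays bounded if
merely $\Delta u,\Delta v\geqslant-1$. For operators in divergence form there
are versions due to Caffarelli \cite{Ca} (H\"older coefficients), Caffarelli
and Kenig \cite{CK} (Dini coefficients), and Matevosyan and Petrosyan
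\cite{MP} (double Dini coefficients, with right-hand sides). We consider
instead
\begin{equation}\label{L}
Lu=\tr\big(A(x)D^2u\big)+b(x)\cdot\nabla u,\qquad
\Lambda^{-1}I\leqslant A\leqslant\Lambda I,\quad |b|\leqslant\Lambda,
\end{equation}
with $A$ symmetric. When $A$ is Lipschitz, $L$ can be rewritten in divergence
form. For H\"older coefficients this is no longer possible, and as far as we
know the following has remained open.

\begin{problem}\label{problem}
Does the Alt--Caffarelli--Friedman estimate hold for the operator \eqref{L}
with H\"older continuous coefficients? Which moduli of continuity suffice?
\end{problem}

The free boundary theory for these operators is otherwise well developed
\cite{FS,DFS}, but in \cite{DFS} the Lipschitz continuity of the solution is
a hypothesis in this setting. De Silva and Savin \cite{DS} obtain Lipschitz
bounds for fully nonlinear equations by compactness, without \eqref{growth},
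under an assumption on the behaviour of the flux condition at infinity.

In this paper we answer both parts of Problem \ref{problem}. Throughout,
$|M|$ is the Hilbert--Schmidt norm of a matrix $M$. The statement
``$Lu\geqslant-1$ in $\{u>0\}$'' means that $u\in W^{2,n}_{\rm loc}(\{u>0\})$
and that the inequality holds almost everywhere in this set.

\begin{theorem}\label{main}
Let $L$ be as in \eqref{L}, with $|A(x)-A(y)|\leqslant\omega(|x-y|)$ for a
continuous nondecreasing function $\omega$ such that
\begin{equation}\label{dini}
\int_0^1\frac{\omega(t)^2}{t}\,dt<\infty .
\end{equation}
Let $u,v$ be a segregated pair with $Lu\geqslant-1$ in $\{u>0\}$ and
$Lv\geqslant-1$ in $\{v>0\}$. Then
$$
u(x)\,v(y)\leqslant C(n,\Lambda,\omega)\,|x-y|^2
\qquad\text{for all }x,y\in B_{1/2}.
$$
\end{theorem}

We deduce this from an estimate at a single point. It requires no continuity
of the coefficients, and the two phases may be governed by different
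operators.

\begin{theorem}\label{pointwise}
Let $k:[0,1]\to[0,\frac1{20}]$ be continuous and nondecreasing. Suppose that
each member of a segregated pair $u,v$ satisfies
\begin{equation}\label{extremal}
\Delta u+k(|x|)\,|D^2u|+|\nabla u|\geqslant-1
\end{equation}
in the viscosity sense in its positivity set. Then
$$
M_u(r)\,M_v(r)\leqslant C(n)\,r^2\exp\Big(48\int_r^1\frac{k(t)^2}{t}\,dt\Big),
\qquad 0<r\leqslant1 .
$$
\end{theorem}

The exponential factor is attained, apart from the value of the constant in
the exponent. In particular Theorem \ref{main} fails for every concave
modulus that violates \eqref{dini}.

\begin{theorem}\label{sharp}
There is an absolute constant $c>0$ with the following property. Let
$n\geqslant2$ and let $\omega:(0,\infty)\to(0,1]$ be concave and
nondecreasing. Then there are an operator \eqref{L} with $\Lambda=2$, $b=0$,
$A(0)=I$ and $|A(x)-A(y)|\leqslant\omega(|x-y|)$ for $x\neq y$, and a
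segregated pair $u,v$, such that $Lu\geqslant0$ in $\{u>0\}$,
$Lv\geqslant0$ in $\{v>0\}$, and
$$
M_u(r)=M_v(r)\geqslant c\,r\exp\Big(c\int_r^1\frac{\omega(t)^2}{t}\,dt\Big),
\qquad 0<r\leqslant 1 .
$$
\end{theorem}

\begin{remark}
In divergence form the loss is of first order. The function
$r^{1-k}\cos\theta$ solves the conductivity equation with radial conductivity
$1$ and angular conductivity $(1-k)^2$. For its positive and negative parts
the left side of \eqref{growth} equals $r^{2-2k}$.
\end{remark}

The proof of Theorem \ref{pointwise} is a maximum principle in the pair of
variables $(x,y)$. Its content is the following lemma.

\begin{lemma}[Two-Point Lemma]\label{twopoint}
Let $k:[0,2]\to[0,\frac12]$ be continuous and nondecreasing, and let
$b_0\geqslant0$, $F>0$. Let $\delta:\R\to(0,\frac12]$ be a $C^2$ function with
\begin{equation}\label{delta}
|\delta'|,\,|\delta''|\leqslant\frac{\delta}{60n},\qquad
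\delta(\log R)>16\,k(R)^2+12\,b_0R\quad\text{for }0<R\leqslant2 .
\end{equation}
Let $u,v$ be a segregated pair with disjoint compact supports in $B_1$, each
satisfying
\begin{equation}\label{extremal2}
\Delta u+k(|x|)\,|D^2u|+b_0|\nabla u|\geqslant-F
\end{equation}
in the viscosity sense in its positivity set. Then for $x\neq y$ in $B_1$,
with $d=|x-y|$ and $R=(2|x|^2+2|y|^2)^{1/2}$,
$$
u(x)\,v(y)\leqslant40F\,d^2\,(R/d)^{\delta(\log R)}
\exp\Big(\int_{\log R}^{\log2}\delta\Big).
$$
\end{lemma}

Doubling the variables in this way goes back to Ishii and Lions \cite{IL}.
Its probabilistic counterpart is the reflection coupling of Lindvall and
Rogers \cite{LR}. That these methods see the square of the oscillation of the
coefficients is known from gradient estimates for a single solution
\cite{IL,PW}, and square Dini conditions also occur in \cite{MM}. Two-point
arguments for the logarithm of a positive solution are used, for instance, in
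\cite{AC}. Here we maximize $\log u(x)+u(x)+\log v(y)+v(y)$ against a
barrier. The linear term of each phase absorbs the right-hand side of the
other one. The slowly varying exponent $\delta$ lets us work with information
at the origin alone.

For H\"older coefficients we recover the estimate in its classical form.

\begin{corollary}\label{energy}
In Theorem \ref{main}, suppose that $A$ and $b$ are H\"older continuous and
that $u,v$ are $C^2$ in their positivity sets. Then $\Phi(r)\leqslant C$ for
$0<r\leqslant\frac18$, where $C$ depends only on $n$, $\Lambda$ and the
H\"older exponent and norms of the coefficients.
\end{corollary}

Our second application concerns free boundaries. Let
$G:[0,\infty]\to[0,\infty]$ be nondecreasing and finite on $[0,\infty)$. We
say that $w\in C(B_1)$ satisfies the \emph{flux condition}
$w^+_\nu\leqslant G(w^-_\nu)$ if this inequality holds at every
$x_0\in B_1\cap\partial\{w>0\}$ that lies on the boundary of a ball contained
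in $\{w>0\}$. Here $\nu$ is the inner normal of the ball at $x_0$, and
$$
w^+_\nu=\liminf_{t\to0^+}\frac{w(x_0+t\nu)}t,\qquad
w^-_\nu=\limsup_{y\to x_0}\frac{w^-(y)}{|y-x_0|}.
$$

\begin{corollary}\label{lipschitz}
Let $L$ be as in Theorem \ref{main}. Let
$w\in C(B_1)\cap W^{2,n}_{\rm loc}(\{w\neq0\})$ satisfy $|w|\leqslant1$,
$w(0)=0$, $|Lw|\leqslant1$ in $\{w\neq0\}$, and
$w^+_\nu\leqslant G(w^-_\nu)$. Then $w^+$ is Lipschitz in $B_{1/4}$, with a
constant depending only on $n,\Lambda,\omega$ and $G$. If $-w$ also satisfies
the flux condition, then $w$ is Lipschitz in $B_{1/4}$.
\end{corollary}

Here too the condition \eqref{dini} is optimal; see Section \ref{se:fb}.

Finally, in the plane we can allow any ellipticity ratio $K$. Let $\alpha(K)$
be the supremum of the exponents $\alpha$ such that
$M_u(r)M_v(r)=O(r^\alpha)$ whenever $u,v$ is a planar segregated pair of
subsolutions of an operator $\tr(AD^2\,\cdot\,)$ with measurable coefficients
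$I\leqslant A\leqslant KI$. Thus $\alpha(1)=2$.

\begin{theorem}\label{planar}
For every $K>1$,
$$
\frac{16K}{K^2+6K+1}\leqslant\alpha(K)<2 .
$$
With $\kappa=\frac{K-1}{K+1}$ we have
$\frac12\kappa^2+O(\kappa^4)\leqslant2-\alpha(K)\leqslant\kappa^2+O(\kappa^4)$
as $K\to1$.
\end{theorem}

Lemma \ref{twopoint} is proved in Section \ref{se:lemma}, and Theorems
\ref{main} and \ref{pointwise} in Section \ref{se:main}. Section
\ref{se:cons} contains the two corollaries and the lower bound for
$\alpha(K)$. All the examples are in Section \ref{se:spiral}.

\section{Proof of the Two-Point Lemma}\label{se:lemma}

For a symmetric matrix $M$ write $M[\xi]=M\xi\cdot\xi$. Given a number
$0\leqslant k\leqslant\frac12$, put
$$
\F(M)=\tr M+k|M|=\max\{\tr(AM):\ A=A^T,\ |A-I|\leqslant k\}.
$$
This function is subadditive, positively homogeneous and invariant under
orthogonal conjugation. It satisfies
\begin{equation}\label{F}
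\F(-p\otimes p)\leqslant-\tfrac12|p|^2,\qquad \F(I)\leqslant\tfrac32n .
\end{equation}
The square in \eqref{dini} comes from the following standard observation.

\begin{lemma}\label{matrix}
If $P[\xi]+Q[\eta]\leqslant2|\xi-\eta|^2$ for all $\xi,\eta\in\R^n$, then
$\F(P)+\F(Q)\leqslant8k^2$.
\end{lemma}

\begin{proof}
Choose $A,B$ within distance $k$ of $I$ such that $\F(P)=\tr(AP)$ and
$\F(Q)=\tr(BQ)$. Apply the hypothesis to corresponding columns of $A^{1/2}$
and $B^{1/2}$ and add. This gives
$\F(P)+\F(Q)\leqslant2|A^{1/2}-B^{1/2}|^2$. Since
$|\sqrt a-1|\leqslant|a-1|$ for $a>0$, both square roots lie within distance
$k$ of $I$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{twopoint}]
Put $\varepsilon=1/(60n)$, $t=\log R$ and $\ell=\log(R/d)$. As
$d\leqslant R\leqslant2$, we have $\ell\geqslant0$ and
$$
\Psi(x,y):=2\log d+\delta(t)\,\ell+\int_t^{\log2}\delta\ \geqslant\ 2\log d .
$$
We must show that $u(x)v(y)\leqslant40Fe^{\Psi}$. Suppose not. The function
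$$
u(x)\,e^{u(x)}\,v(y)\,e^{v(y)}\,e^{-\Psi(x,y)}
$$
is continuous on the compact set $\supp u\times\supp v$, where $d>0$, and its
maximum exceeds $40F$. From now on $(x,y)$ is a maximum point, and we write
$u=u(x)$, $v=v(y)$. Since $u,v\leqslant1$ and $40e^{-2}>16/3$,
\begin{equation}\label{large}
uv\geqslant\tfrac{16}3Fd^2 .
\end{equation}
We use $\F$ with $k=k(R)$. Note that $k(|x|),k(|y|)\leqslant k(R)$.

\smallskip
\emph{The barrier.} Let $t_0$ be the value of $t$ at the maximum point, and
put $\delta_0=\delta(t_0)$ and $\lambda=2-\delta_0\in[\frac32,2]$. Up to an
additive constant,
$$
\Psi=\lambda\log d+E,\qquad
E=(\delta(t)-\delta_0)\,\ell-\int_{t_0}^t(\delta-\delta_0).
$$
Taking derivatives in $\R^{2n}$, at the maximum point we have
$\nabla E=\delta'\ell\,\nabla t$ and
$$
D^2E=\ell\,(\delta''\,\nabla t\otimes\nabla t+\delta'D^2t)
+\delta'\,(\nabla t\otimes\nabla\ell+\nabla\ell\otimes\nabla t
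-\nabla t\otimes\nabla t).
$$
Here $|\nabla t|=\sqrt2/R$ and $|\nabla\ell|\leqslant2\sqrt2/d$, and the
operator norm of $D^2t$ is $\|D^2t\|=2/R^2$. Because $d/R=e^{-\ell}$,
\begin{equation}\label{E}
\begin{aligned}
d\,|\nabla E|&\leqslant\sqrt2\,\ell e^{-\ell}\varepsilon\delta_0
\leqslant\varepsilon\delta_0,\\
d^2\|D^2E\|&\leqslant(4\ell e^{-2\ell}+8e^{-\ell}+2e^{-2\ell})\,
\varepsilon\delta_0\leqslant11\varepsilon\delta_0 .
\end{aligned}
\end{equation}
Choose coordinates so that $x-y=d\,e_1$, and write $\xi=(\xi_1,\xi')$. The
vectors
$$
p=\nabla_x\Psi=\frac\lambda d\,e_1+\nabla_xE,\qquad
q=\nabla_y\Psi=-\frac\lambda d\,e_1+\nabla_yE
$$
satisfy
\begin{equation}\label{pq}
1/d\leqslant|p|,\,|q|\leqslant3/d .
\end{equation}

Let $f=\log u+u$ and $g=\log v+v$, defined on the two positivity sets. Then
$f+g-\Psi$ has a local maximum at $(x,y)$. By the theorem on sums
\cite[Theorem 3.2]{CIL} there are symmetric matrices $X,Y$ such that $(p,X)$
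lies in the closed second order superjet of $f$ at $x$, the pair $(q,Y)$ lies
in that of $g$ at $y$, and
\begin{equation}\label{sums}
X[\xi]+Y[\eta]\leqslant D^2\Psi[(\xi,\eta)]
+\frac{\varepsilon\delta_0}{d^2}\,(|\xi|^2+|\eta|^2)
\qquad\text{for all }\xi,\eta .
\end{equation}
Set $P=X+p\otimes p$ and $Q=Y+q\otimes q$. We estimate $\F(P)+\F(Q)$ from
both sides.

\smallskip
\emph{The lower bound.} Let $H$ be the inverse of the function
$s\mapsto\log s+s$, so that $u=H(f)$. At $f(x)$ we have $H'=u/(1+u)$ and
$H''=H'/(1+u)^2$. Hence the closed superjet of $u$ at $x$ contains
$$
\frac u{1+u}\,\big(p,\ P-m\,p\otimes p\big),\qquad\text{where}\quad
m=1-\frac1{(1+u)^2}\geqslant\frac34u .
$$
By \eqref{extremal2}, $\F(P-m\,p\otimes p)+b_0|p|\geqslant-2F/u$. Using
subadditivity, \eqref{F} and \eqref{pq}, we obtain
$$
d^2\F(P)\geqslant\frac38u-\frac{2Fd^2}u-3b_0d .
$$
The same holds for $Q$ and $v$. Adding the two and using \eqref{large},
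\begin{equation}\label{lower}
d^2\big(\F(P)+\F(Q)\big)\geqslant
(u+v)\Big(\frac38-\frac{2Fd^2}{uv}\Big)-6b_0d\geqslant-6b_0R .
\end{equation}

\smallskip
\emph{The upper bound.} We have
$d^2D^2(\log d)[(\xi,\eta)]=|\xi'-\eta'|^2-(\xi_1-\eta_1)^2$. By \eqref{E},
$$
d^2(p\cdot\xi)^2\leqslant\lambda^2\xi_1^2+5\varepsilon\delta_0|\xi|^2,\qquad
d^2(q\cdot\eta)^2\leqslant\lambda^2\eta_1^2+5\varepsilon\delta_0|\eta|^2 .
$$
Let $T\eta=(-\eta_1,\eta')$. Since $\lambda=2-\delta_0$,
$$
\lambda\big(|\xi'-\eta'|^2-(\xi_1-\eta_1)^2\big)+\lambda^2(\xi_1^2+\eta_1^2)
=\lambda|\xi-T\eta|^2-\lambda\delta_0(\xi_1^2+\eta_1^2).
$$
It now follows from \eqref{sums} and \eqref{E} that the matrices
$$
P_0=d^2P-Z,\qquad Q_0=d^2Q-Z,\qquad\text{with}\quad
Z=17\varepsilon\delta_0I-\lambda\delta_0\,e_1\otimes e_1,
$$
satisfy $P_0[\xi]+Q_0[\eta]\leqslant2|\xi-T\eta|^2$. Lemma \ref{matrix},
applied to $P_0$ and $TQ_0T$, gives $\F(P_0)+\F(Q_0)\leqslant8k(R)^2$. By
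\eqref{F},
$$
\F(Z)\leqslant\Big(\frac{17}{40}-\frac34\Big)\delta_0\leqslant-\frac{\delta_0}4 .
$$
Therefore
\begin{equation}\label{upper}
d^2\big(\F(P)+\F(Q)\big)\leqslant8k(R)^2-\frac{\delta_0}2 .
\end{equation}
Together, \eqref{lower} and \eqref{upper} give
$\delta(\log R)\leqslant16k(R)^2+12b_0R$, which contradicts \eqref{delta}.
\end{proof}

\section{Proofs of the Main Theorems}\label{se:main}

To apply the lemma we have to cut off the two phases and choose the function
$\delta$. Since right-hand sides are allowed, the cut-off can be additive.

\begin{proof}[Proof of Theorem \ref{pointwise}]
Let $r_0=1/200$. The claim is trivial for $r\geqslant r_0$. For
$j\geqslant1$ and $x\in B_1$ set
$$
u_j(x)=\big(u(r_0x)-|x|^2-1/j\big)^+,\qquad
v_j(x)=\big(v(r_0x)-|x|^2-1/j\big)^+ .
$$
These form a segregated pair with disjoint compact supports in $B_1$. By
\eqref{F} they satisfy \eqref{extremal2} with $k(r_0|x|)$ in place of
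$k(|x|)$, with $b_0=r_0$ and with $F=4n$.

Define
$$
m(t)=16\,k(r_0e^t)^2+12\,r_0e^t\qquad\text{for }t\leqslant\log2,
$$
and $m(t)=m(\log2)$ for larger $t$. Then $m$ is nondecreasing and
$0<m\leqslant0.16$. With $\varepsilon=1/(60n)$, the function
$\varrho(h)=\frac\varepsilon\pi\sech(\varepsilon h)$ is an even probability
density with $|\varrho'|,|\varrho''|\leqslant\varepsilon\varrho$. Put
$\delta=3\,m*\varrho$. Then $\delta\leqslant\frac12$ and
$|\delta'|,|\delta''|\leqslant\varepsilon\delta$. Since $m$ is nondecreasing,
$\delta\geqslant\frac32m>m$. Thus \eqref{delta} holds. Translating an
interval by $h$ changes the integral of $m$ over it by at most $|h|$. Hence,
for $0<\rho\leqslant1$,
\begin{equation}\label{intdelta}
\int_{\log2\rho}^{\log2}\delta\leqslant3\int_{\log2\rho}^{\log2}m+C(n)
\leqslant48\int_{r_0\rho}^1\frac{k(t)^2}t\,dt+C(n).
\end{equation}

Let $x,y\in B_\rho$ be distinct, so that $d\leqslant R\leqslant2\rho$. We
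have $d^2(R/d)^{\delta}\leqslant R^2$, and
$R^2\exp\big(\int_{\log R}^{\log2}\delta\big)$ increases with $R$. Lemma
\ref{twopoint} and \eqref{intdelta} give
$$
M_{u_j}(\rho)\,M_{v_j}(\rho)\leqslant
C(n)\,\rho^2\exp\Big(48\int_{r_0\rho}^1\frac{k(t)^2}t\,dt\Big).
$$
Finally $M_u(r_0\rho)\leqslant M_{u_j}(\rho)+\rho^2+1/j$, and likewise for
$v$. Multiply these two inequalities, use $u_j,v_j\leqslant1$, and let
$j\to\infty$. This proves the claim for $r=r_0\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{dini}, $\omega(0)=0$. Fix $\rho=\rho(\Lambda,\omega)>0$ with
$\rho\Lambda^{3/2}\leqslant\frac12$ and
$\Lambda\,\omega(\rho\sqrt\Lambda)\leqslant\frac1{20}$. Given
$x\in B_{1/2}$, let $S=A(x)^{1/2}$ and
$$
\tilde u(z)=u(x+\rho Sz),\qquad\tilde v(z)=v(x+\rho Sz),\qquad z\in B_1 .
$$
Almost everywhere in its positivity set, $\tilde u$ satisfies
$\tr(\tilde AD^2\tilde u)+|\nabla\tilde u|\geqslant-1$, where
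$\tilde A(z)=S^{-1}A(x+\rho Sz)S^{-1}$. Moreover
$$
|\tilde A(z)-I|\leqslant k(|z|),\qquad
k(t):=\Lambda\,\omega(\rho\sqrt\Lambda\,t).
$$
Subsolutions of class $W^{2,n}_{\rm loc}$ of a uniformly elliptic equation
are viscosity subsolutions \cite{CCKS}. So $\tilde u$, and likewise
$\tilde v$, satisfies \eqref{extremal}. By Theorem \ref{pointwise} and
\eqref{dini}, $\tilde u(0)\tilde v(z)\leqslant C|z|^2$ for $z\in B_1$. This
is the assertion when $|x-y|<\rho/\sqrt\Lambda$. For the remaining $y$ it
follows from $u,v\leqslant1$.
\end{proof}

\section{Energy Bounds, Lipschitz Regularity and Planar Exponents}
\label{se:cons}

We use the following theorem of Hueber and Sieveking \cite{HS}. In the unit
ball of $\R^n$, $n\geqslant3$, the Green function of an operator \eqref{L}
with H\"older coefficients is comparable to that of the Laplacian. The
constants depend only on $n$, $\Lambda$ and the H\"older data. By scaling,
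the same constants serve in all smaller balls.

\begin{proof}[Proof of Corollary \ref{energy}]
First let $n\geqslant3$. The function $U=((u-1/j)^+)^2$ is $C^{1,1}$ in a
neighbourhood of $\overline B_{2r}$, and
$$
LU\geqslant2\Lambda^{-1}|\nabla u|^2\chi_{\{u>1/j\}}-2u
\qquad\text{almost everywhere.}
$$
Let $\Gamma$ be the Green function of $L$ in $B_{2r}$. The integral
$\int\Gamma(0,y)\,LU(y)\,dy$ equals an average of $U$ over $\partial B_{2r}$
minus $U(0)$, so it is at most $M_u(2r)^2$. Letting $j\to\infty$,
$$
\int_{B_r}\frac{|\nabla u|^2}{|y|^{n-2}}\,dy
\leqslant C\,M_u(2r)\big(M_u(2r)+r^2\big).
$$
If $n=2$, add a dummy variable and apply this with $2r$ in place of $r$. The
three-dimensional ball of radius $2r$ contains $B_r\times(-r,r)$, so we get
the same bound with $M_u(4r)$ in place of $M_u(2r)$. Now multiply the bounds
for $u$ and $v$, and use $M_u(4r)M_v(4r)\leqslant Cr^2$ together with
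$u,v\leqslant1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lipschitz}]
Theorem \ref{main} applies to $w^+$ and $w^-$; call its constant $C_0$. Let
$x\in B_{1/4}$ with $w(x)>0$, and let $\rho\leqslant|x|$ be the distance from
$x$ to $\{w\leqslant0\}$. It is attained at some $x_0\in B_{1/2}$. Put
$\nu=(x-x_0)/\rho$. The Krylov--Safonov Harnack inequality and the Hopf
barrier in the ball of radius $\rho$ about $x$ (see \cite[Chapters 3 and
9]{GT}) give
$$
w^+_\nu\geqslant c\,w(x)/\rho-C\rho .
$$
For $y$ near $x_0$ and $t=|y-x_0|$ we have
$w(x_0+t\nu)\,w^-(y)\leqslant4C_0t^2$. So if $w_\nu^+>1$, then
$w^-_\nu\leqslant4C_0$. By the flux condition,
$w^+_\nu\leqslant\max\{1,G(4C_0)\}$ in all cases. Hence
$w(x)\leqslant C\rho$.

By Harnack's inequality, $0<w\leqslant C\rho$ on the ball of radius $\rho/2$
about $x$. The interior $W^{2,p}$ estimate for continuous coefficients, with
$p>n$, then gives $|\nabla w(x)|\leqslant C$. Since $w^+$ is continuous and
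vanishes off $\{w>0\}$, it is Lipschitz in $B_{1/4}$. The last assertion
follows by applying this to $-w$.
\end{proof}

In the plane, a positive matrix is described up to a factor by one complex
number. This allows us to replace Lemma \ref{matrix} by an eigenvalue
computation that is valid for all $K$.

\begin{proof}[Proof of the lower bound in Theorem \ref{planar}]
Put $S=K^{1/2}+K^{-1/2}$ and
$$
\alpha_0=\frac{16}{4+S^2}=\frac{16K}{K^2+6K+1}=2-\frac{2\kappa^2}{2-\kappa^2}.
$$
Fix $0<\alpha<\alpha_0$. Replace $u$ by $(u-|x|^2-1/j)^+$, and $v$ likewise.
In their positivity sets the new functions satisfy
$\max_{I\leqslant A\leqslant KI}\tr(AD^2u)\geqslant-4K$ in the viscosity
sense. As in Section \ref{se:main}, it suffices to bound
$$
\Gamma=\sup_{x\neq y}\frac{u(x)v(y)}{|x-y|^\alpha}
$$
independently of $j$.

We may assume that $\Gamma>0$. It is then attained at a point $(x,y)$, and we
choose coordinates with $x-y=d\,e_1$, $0<d\leqslant2$. Note that
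$u(x),v(y)\geqslant\Gamma d^\alpha$. Let $\varepsilon>0$. Apply the theorem
on sums to $\log u+\log v-\alpha\log d$, and form $P,Q$ as in Section
\ref{se:lemma}. Then
\begin{multline}\label{plane}
d^2\big(P[\xi]+Q[\eta]\big)\leqslant
\alpha\big((\xi_2-\eta_2)^2-(\xi_1-\eta_1)^2+\alpha(\xi_1^2+\eta_1^2)\big)\\
+\varepsilon(|\xi|^2+|\eta|^2).
\end{multline}
The differential inequalities provide matrices $A,B$ between $I$ and $KI$
with
\begin{equation}\label{plane2}
d^2\tr(AP),\ d^2\tr(BQ)\ \geqslant\ -4Kd^{2-\alpha}/\Gamma\
\geqslant\ -16K/\Gamma .
\end{equation}
Define $w_1,w_2$ in the upper half-plane by
$$
\frac A{A_{11}}=\begin{pmatrix}1&\re w_1\\ \re w_1&|w_1|^2\end{pmatrix},
\qquad
\frac B{B_{11}}=\begin{pmatrix}1&-\re w_2\\ -\re w_2&|w_2|^2\end{pmatrix}.
$$
Then $|w_i|^2\leqslant K$. Also $1+|w_i|^2\leqslant S\im w_i$, because
$\tr A\leqslant S\sqrt{\det A}$ and similarly for $B$.

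Consider the Hermitian form $|z_1+z_2|^2-|w_1z_1-w_2z_2|^2$ on $\C^2$. Its
characteristic polynomial is
$$
\chi(\lambda)=\lambda^2+(|w_1|^2+|w_2|^2-2)\lambda-|w_1+w_2|^2 .
$$
With $h=\im(w_1+w_2)$,
$$
\chi(\alpha_0)\leqslant\alpha_0^2+(Sh-4)\alpha_0-h^2
\leqslant\alpha_0^2-4\alpha_0+\tfrac14S^2\alpha_0^2=0 .
$$
So the form is at least $\alpha_0$ at some unit vector $(z_1,z_2)$. Apply
\eqref{plane} to the real parts and to the imaginary parts of
$\xi=z_1(1,w_1)$ and $\eta=z_2(-1,w_2)$, and add. The result is
$$
d^2\Big(\frac{|z_1|^2}{A_{11}}\tr(AP)+\frac{|z_2|^2}{B_{11}}\tr(BQ)\Big)
\leqslant\alpha(\alpha-\alpha_0)+\varepsilon(1+K).
$$
By \eqref{plane2} the left side is at least $-16K/\Gamma$. Letting
$\varepsilon\to0$ we obtain $\Gamma\leqslant16K/(\alpha(\alpha_0-\alpha))$.
\end{proof}

\section{Spiral Pairs}\label{se:spiral}

Our operators are of the type studied by Gilbarg and Serrin \cite{GS}, with
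the principal axes turned by $45^\circ$ from the radial direction. Spiral
interfaces have appeared before, in problems with two different constant
operators \cite{CDS} and in asymmetric competition systems \cite{TVZ}. Here
both phases are governed by one and the same operator.

Use polar coordinates $(r,\theta)$ in the plane, with unit vectors
$e_r,e_\theta$, and let $s=\log r$. For a smooth function $\tau(s)$ with
values in $(0,\frac12)$ put
\begin{equation}\label{A}
A=I+2\tau\,(e_r\otimes e_\theta+e_\theta\otimes e_r),\qquad
Lu=\Delta u+4\tau\,\partial_r(r^{-1}\partial_\theta u),
\end{equation}
and $A(0)=I$. Away from the origin the eigenvalues of $A$ are $1\pm2\tau$.
Let
$$
\vartheta=\theta-\int_0^s\tau,\qquad D=\{r>0,\ 0<\vartheta<\pi\}.
$$
The spiral domains $D$ and $-D$ are disjoint, and $A(-x)=A(x)$. It is
therefore enough to construct $u$ in $D$, extend it by zero, and take
$v(x)=u(-x)$.

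Write $u=r\,w(s,\vartheta)$, $\sigma=\tau'$ and $N=1-3\tau^2$. In the
variables $(s,\theta)$ one has
$rLu=w_{ss}+2w_s+w+w_{\theta\theta}+4\tau w_{s\theta}$. In the variables
$(s,\vartheta)$ this becomes
\begin{equation}\label{polar}
r\,Lu=w_{ss}+2w_s+w+Nw_{\vartheta\vartheta}+2\tau w_{s\vartheta}
-(2\tau+\sigma)\,w_\vartheta .
\end{equation}

\subsection{Logarithmic spirals and the upper bound in Theorem \ref{planar}}

Let $\tau$ be constant. By \eqref{polar}, the function
$r^\gamma e^{m\vartheta}$ solves $Lu=0$ exactly when
$Nm^2-2\tau(2-\gamma)m+\gamma^2=0$. The roots $m$ have imaginary parts $\pm1$
when
\begin{equation}\label{gamma}
N\gamma^2-\tau^2(2-\gamma)^2-N^2=0 .
\end{equation}
In that case
$$
u=r^\gamma\,e^{\tau(2-\gamma)\vartheta/N}\sin\vartheta
$$
is a positive solution in $D$ that vanishes on both boundary spirals. The
left side of \eqref{gamma} is negative at $\gamma=0$ and equals
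$2\tau^2-9\tau^4$ at $\gamma=1$. So for $0<\tau<\sqrt2/3$ there is a root
$\gamma\in(0,1)$, and $\gamma=1-\tau^2+O(\tau^4)$ as $\tau\to0$.

After multiplying $A$ and $u$ by constants, we conclude that
$\alpha(K)\leqslant2\gamma<2$ whenever $2\tau\leqslant\kappa$. For small
$\kappa$ the choice $\tau=\kappa/2$ gives
$\alpha(K)\leqslant2-\frac12\kappa^2+O(\kappa^4)$. This completes the proof
of Theorem \ref{planar}. For example, $K=3$ and $\tau=\frac14$ give two
disjoint phases, each of order $\gamma=(\sqrt{715}-4)/24<0.95$.

\subsection{Spirals of variable pitch and the proof of Theorem \ref{sharp}}
\label{se:variable}

It suffices to treat $n=2$. In higher dimensions we let everything depend on
$(x_1,x_2)$ only and complete $A$ by an identity block. In this subsection
$C$ and the constants implied by $O(\cdot)$ are absolute.

Let $\bar\omega(s)=\omega(e^s)$ and
$\varrho(h)=\frac3{2\pi}\sech\frac{3h}2$. For a small absolute constant
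$\varepsilon>0$, to be fixed below, set
$$
\tau=\varepsilon\,\bar\omega*\varrho .
$$
The function $\bar\omega$ is nondecreasing. By concavity $\omega(r)/r$ is
nonincreasing, so $\bar\omega(s+h)\leqslant e^{|h|}\bar\omega(s)$. Also,
$\sigma=\tau'$ is the convolution of $\varrho$ with a nonnegative measure,
and $|\varrho'|\leqslant\frac32\varrho$,
$|\varrho''|\leqslant\frac94\varrho$. Consequently
\begin{equation}\label{tau}
\tfrac12\varepsilon\bar\omega\leqslant\tau\leqslant C\varepsilon\bar\omega,
\qquad0\leqslant\sigma\leqslant\tfrac32\tau,\qquad
|\sigma'|\leqslant\tfrac32\sigma,\qquad|\sigma''|\leqslant\tfrac94\sigma .
\end{equation}

We first check the modulus of continuity of \eqref{A}. By \eqref{tau},
$|A-I|\leqslant C\varepsilon\omega(r)$ and
$|\nabla A|\leqslant C\varepsilon\omega(r)/r$. Let $|x|\geqslant|y|$ and
$h=|x-y|>0$. If $h\geqslant|x|/2$, the first bound gives
$|A(x)-A(y)|\leqslant C\varepsilon\omega(h)$. If $h<|x|/2$, the segment from
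$x$ to $y$ lies in $\{r\geqslant h\}$, and the second bound gives the same.
For small $\varepsilon$ the matrix $A$ therefore has the required properties.

Now take $w=e^g\sin\vartheta$, where
$$
g=a(s)+\tau\vartheta+\mu\sin\vartheta,\qquad
\mu=8\tau^3+2\sigma,\qquad
a(s)=H\tau(s)+\frac12\int_s^0\tau^2,
$$
and $H>0$ is a constant to be chosen. By \eqref{polar},
$r\,Lu=e^g(J_1\sin\vartheta+J_2\cos\vartheta)$, with
\begin{align*}
J_1&=g_{ss}+g_s^2+2g_s+3\tau^2+N(g_{\vartheta\vartheta}+g_\vartheta^2)
+2\tau(g_{s\vartheta}+g_sg_\vartheta)-(2\tau+\sigma)g_\vartheta,\\
J_2&=2Ng_\vartheta+2\tau g_s-2\tau-\sigma .
\end{align*}
From \eqref{tau} we get $|\mu'|+|\mu''|\leqslant C\sigma$, and hence
$|g_s|\leqslant\frac12\tau^2+(H+C)\sigma$. If $\varepsilon$ is small in terms
of $H$, then $2N\geqslant1$ and
\begin{equation}\label{gs}
2\tau|g_s|\leqslant\tau^3+\sigma .
\end{equation}
Since $g_\vartheta=\tau+\mu\cos\vartheta$, it follows that
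$$
|J_2-2N\mu\cos\vartheta|=|-6\tau^3+2\tau g_s-\sigma|\leqslant\mu .
$$
Thus, for $0<\vartheta<\pi$,
\begin{equation}\label{J2}
J_2\cos\vartheta\geqslant\mu\cos^2\vartheta-\mu\geqslant-\mu\sin\vartheta .
\end{equation}

In $J_1$ we drop the term $g_s^2\geqslant0$. We have
$g_{ss}+2g_s=a''+2a'+O(\mu)$ and $g_\vartheta=\tau+O(\mu)$. The terms
$g_{\vartheta\vartheta}$, $g_{s\vartheta}$ and, by \eqref{gs},
$\tau g_sg_\vartheta$ are all $O(\mu)$. The remaining terms of order $\tau^2$
add up to $3\tau^2+\tau^2-2\tau^2$. So there is an absolute constant $C_1$,
independent of $H$, with
$$
J_1\geqslant a''+2a'+2\tau^2-C_1\mu .
$$
By \eqref{tau},
$$
a''+2a'=H(\sigma'+2\sigma)-\tau^2-\tau\sigma
\geqslant\tfrac12H\sigma-\tau^2-\sigma .
$$
Therefore
$$
J_1-\mu\geqslant\big(\tfrac12H-2C_1-3\big)\sigma
+\big(1-8(C_1+1)\tau\big)\tau^2 .
$$
Take $H=4C_1+6$, and then fix $\varepsilon$ so small that the earlier
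requirements hold and $8(C_1+1)\tau\leqslant1$. Then $J_1\geqslant\mu$, and
\eqref{J2} gives $Lu\geqslant0$ in $D$.

For $r\leqslant1$ we have $g\leqslant C+|s|/2$, so $u\leqslant Cr^{1/2}$.
Hence the extension of $u$ by zero is continuous and bounded in $B_1$. On the
curve $\vartheta=\pi/2$,
\begin{equation}\label{big}
u\geqslant r\exp\Big(\frac12\int_s^0\tau^2\Big)
\geqslant r\exp\Big(\frac{\varepsilon^2}8\int_r^1\frac{\omega(t)^2}t\,dt\Big).
\end{equation}
Dividing $u$ by an absolute constant makes $u\leqslant1$ and proves Theorem
\ref{sharp}.\qed

\subsection{Optimality in Corollary \ref{lipschitz}}\label{se:fb}

Let $\omega$ be as in Theorem \ref{sharp}, with $\omega(0^+)=0$, and suppose
that \eqref{dini} fails. Let $L$, $D$ and $u$ be as in Section
\ref{se:variable}. We first replace $u$ by a solution.

Put $\psi=r^{1/4}\cos(\vartheta/2-\pi/4)$. The cosine is at least $1/\sqrt2$
in $D$, so \eqref{polar} gives
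$r^2L\psi=(\frac1{16}-\frac14+O(\tau))\psi<0$ there, after decreasing
$\varepsilon$ if necessary. Also $u\leqslant C\psi$ in $D\cap B_1$. Solve
$LU_j=0$ in $D\cap\{1/j<r<1\}$ with boundary values $u$. By comparison,
$u\leqslant U_j\leqslant C\psi$. The coefficients and the two spirals are
smooth away from the origin. So a subsequence converges to a solution $U$ in
$D\cap B_1$ which vanishes on the spirals, is smooth up to them for $0<r<1$,
and satisfies $u\leqslant U\leqslant C\psi$. Extend $U$ by zero and let
$$
W(x)=U(x)-U(-x).
$$
Then $W$ is continuous, $W(0)=0$, and $LW=0$ in $\{W\neq0\}$.

After rescaling, the coefficients and the spirals are uniformly smooth in the
annuli $\{r/2<|x|<2r\}$, $r<\frac12$. By the interior and boundary Harnack
inequalities \cite{Ba}, the Hopf lemma and the boundary gradient estimate,
$|\nabla U|$ is comparable to $r^{-1}\max_{|x|=r}U$ at both points of
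$\partial D\cap\partial B_r$, uniformly in $r$. Hence the normal derivatives
of $W^+$ and $W^-$ are comparable along the free boundary in
$B_{1/2}\setminus\{0\}$. At the origin the flux condition is vacuous. Indeed,
$\int_{-\infty}^0\tau\geqslant\int_{-\infty}^0\tau^2=\infty$, so the spirals
wind infinitely often and neither phase contains a ball touching the origin.

After a rescaling and a normalization, both $W$ and $-W$ thus satisfy all the
hypotheses of Corollary \ref{lipschitz} except \eqref{dini}, with $G(t)=Ct$.
By \eqref{big}, neither $W^+$ nor $W^-$ is Lipschitz at the origin.

\subsection{On the planar exponent}

Theorem \ref{planar} determines the order of $2-\alpha(K)$ as $K\to1$, but
leaves a factor of two in the leading coefficient. We do not know the exact
value of $\alpha(K)$ for any $K>1$, nor whether $\alpha(K)\to0$ as
$K\to\infty$.

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman,
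\emph{Variational problems with two phases and their free boundaries},
Trans. Amer. Math. Soc. \textbf{282} (1984), 431--461.

\bibitem{AC} B. Andrews and J. Clutterbuck,
\emph{Proof of the fundamental gap conjecture},
J. Amer. Math. Soc. \textbf{24} (2011), 899--916.

\bibitem{Ba} P. Bauman,
\emph{Positive solutions of elliptic equations in nondivergence form and
their adjoints}, Ark. Mat. \textbf{22} (1984), 153--173.

\bibitem{Ca} L. A. Caffarelli,
\emph{A Harnack inequality approach to the regularity of free boundaries.
III}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{15} (1988), 583--602.

\bibitem{CCKS} L. A. Caffarelli, M. G. Crandall, M. Kocan and A. \'Swi\c ech,
\emph{On viscosity solutions of fully nonlinear equations with measurable
ingredients}, Comm. Pure Appl. Math. \textbf{49} (1996), 365--397.

\bibitem{CDS} L. A. Caffarelli, D. De Silva and O. Savin,
\emph{Two-phase anisotropic free boundary problems and applications to the
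Bellman equation in 2D}, Arch. Ration. Mech. Anal. \textbf{228} (2018),
477--493.

\bibitem{CJK} L. A. Caffarelli, D. Jerison and C. E. Kenig,
\emph{Some new monotonicity theorems with applications to free boundary
problems}, Ann. of Math. (2) \textbf{155} (2002), 369--404.

\bibitem{CK} L. A. Caffarelli and C. E. Kenig,
\emph{Gradient estimates for variable coefficient parabolic equations and
singular perturbation problems}, Amer. J. Math. \textbf{120} (1998), 391--439.

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions,
\emph{User's guide to viscosity solutions of second order partial
differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{DFS} D. De Silva, F. Ferrari and S. Salsa,
\emph{Two-phase problems with distributed sources: regularity of the free
boundary}, Anal. PDE \textbf{7} (2014), 267--310.

\bibitem{DS} D. De Silva and O. Savin,
\emph{Lipschitz regularity of solutions to two-phase free boundary problems},
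Int. Math. Res. Not. IMRN (2019), no. 7, 2204--2222.

\bibitem{FS} F. Ferrari and S. Salsa,
\emph{Regularity of the free boundary in two-phase problems for linear
elliptic operators}, Adv. Math. \textbf{214} (2007), 288--322.

\bibitem{FH} S. Friedland and W. K. Hayman,
\emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the
growth of subharmonic functions}, Comment. Math. Helv. \textbf{51} (1976),
133--161.

\bibitem{GS} D. Gilbarg and J. Serrin,
\emph{On isolated singularities of solutions of second order elliptic
differential equations}, J. Analyse Math. \textbf{4} (1955/56), 309--340.

\bibitem{GT} D. Gilbarg and N. S. Trudinger,
\emph{Elliptic partial differential equations of second order}, 2nd ed.,
Springer, Berlin, 1983.

\bibitem{HS} H. Hueber and M. Sieveking,
\emph{Uniform bounds for quotients of Green functions on $C^{1,1}$-domains},
Ann. Inst. Fourier (Grenoble) \textbf{32} (1982), 105--117.

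\bibitem{IL} H. Ishii and P.-L. Lions,
\emph{Viscosity solutions of fully nonlinear second-order elliptic partial
differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{LR} T. Lindvall and L. C. G. Rogers,
\emph{Coupling of multidimensional diffusions by reflection},
Ann. Probab. \textbf{14} (1986), 860--872.

\bibitem{MP} N. Matevosyan and A. Petrosyan,
\emph{Almost monotonicity formulas for elliptic and parabolic operators with
variable coefficients}, Comm. Pure Appl. Math. \textbf{64} (2011), 271--311.

\bibitem{MM} V. Maz'ya and R. McOwen,
\emph{Asymptotics for solutions of elliptic equations in double divergence
form}, Comm. Partial Differential Equations \textbf{32} (2007), 191--207.

\bibitem{PW} E. Priola and F.-Y. Wang,
\emph{Gradient estimates for diffusion semigroups with singular
coefficients}, J. Funct. Anal. \textbf{236} (2006), 244--264.

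\bibitem{TVZ} S. Terracini, G. Verzini and A. Zilio,
\emph{Spiraling asymptotic profiles of competition-diffusion systems},
Comm. Pure Appl. Math. \textbf{72} (2019), 2578--2620.

\end{thebibliography}

\end{document}
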